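\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\F}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zp}{\mathbb Z_{(p)}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\im}{im}

\title{Van Kampen's theorem at odd primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $2$-skeleton of the $6$-simplex does not embed in any $4$-dimensional homology sphere, over any field, even a singular one. In characteristic $2$ this is van Kampen's theorem. In the other characteristics it follows from a new embedding obstruction, one for each prime $p$, which exists in all dimensions. For group actions the obstruction is sharp. For $d\geq3$, the least dimension of an orientable mod $p$ acyclic manifold on which a product of $d$ nonabelian free groups acts properly is exactly $d+2+\lceil (d-2)/(p-1)\rceil$.
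\end{abstract}
\maketitle

\section{Introduction}

In the 1930s, van Kampen and Flores found $e$-dimensional complexes that do not embed in $\mathbb S^{2e}$ (\cite{vK}, \cite{Flores}). These are the $e$-skeleton $\Delta^e_{2e+2}$ of the $(2e+2)$-simplex and the join of $e+1$ triples of points. Bestvina, Kapovich and Kleiner later used the second example to show that the product $F_2^d$ of $d$ free groups cannot act properly on a contractible manifold of dimension less than $2d$ (\cite{BKK}).

Both proofs count intersection points modulo $2$, and the underlying obstruction has order $2$. One might therefore hope that such phenomena go away when the prime $2$ is inverted. To a large extent they do. Avramidi built a compact manifold of dimension only $d+3$ with fundamental group $F_2^d$ and rationally acyclic universal cover (\cite{Av}). He asked for the smallest dimension of such rational models, and whether obstructions to thickening a complex to a manifold are always torsion. Avramidi, Okun and Schreve used the blindness of the van Kampen obstruction to odd primes to disprove the mod $p$ Singer conjecture in dimension $7$ (\cite{AOS}).

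For $2$-complexes in dimension $4$ there are further obstructions. The first were found by Freedman, Krushkal and Teichner (\cite{FKT}). Odd primes enter in the examples of Avramidi and Nguy$\tilde{\hat{\mathrm e}}$n-Phan (\cite{ANP}), which fail to embed because $a^rb^s$ is not a $p$-th power in the nilpotent quotients of a free group of large class. But both arguments need certain linking numbers $r,s$ to be nonzero, and they get this from the theorem of Conway and Gordon (\cite{CG}) that $r$ and $s$ are odd. So they, too, rest on the prime $2$.

In this paper we give an obstruction that uses a single, arbitrary prime $p$. It detects van Kampen's original complexes, and in dimension $4$ it does so for every $p$.

\subsection*{Main results}
Write $|\sigma|$ for the number of vertices of a simplex $\sigma$. For a field $k$, a \emph{$k$-homology $n$-sphere} is a finite simplicial complex in which the link of each simplex $\sigma$, including the empty one, has the $k$-homology of $\mathbb S^{n-|\sigma|}$. It need not be a manifold. For instance, every oriented closed $4$-orbifold with $b_1=b_2=0$ is a $\mathbb Q$-homology $4$-sphere. Linking numbers in its vertex links are fractions, so there is no parity to appeal to.

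\begin{theorem}\label{four}
Let $k$ be any field. Neither $\Delta^2_6$ nor the join of three triples of points embeds topologically in a $k$-homology $4$-sphere.
\end{theorem}

This is the first case of a statement in all dimensions. By a \emph{van Kampen--Flores complex} we mean any join of complexes of the form $\Delta^a_{2a+2}$ with $a\geq0$, as in \cite{Gr}. Note that $\Delta^0_2$ is a triple of points.

\begin{theorem}\label{spheres}
Let $K$ be a van Kampen--Flores complex of dimension $e\geq2$ and let $S$ be an $\F$-homology $n$-sphere. Suppose that $K$ embeds in $S$ or, more generally, that some compact subset of $S$ maps onto $K$ with $\F$-acyclic\footnote{In \v Cech cohomology.} point inverses. Then
\[ n\;\geq\; e+2+\left\lceil\frac{e-1}{p-1}\right\rceil .\]
\end{theorem}

For $p=2$ this is the classical bound $n\geq 2e+1$. The second hypothesis also gives information about the ordinary sphere. For example, no compact polyhedron in $\mathbb R^4$ admits a PL map onto $\Delta^2_6$ with rationally acyclic fibers. Theorems \ref{four} and \ref{spheres} are proved in Section \ref{embed}.

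For group actions we show that the bound given by our obstruction is exact. Put
\[ n(d,p)=d+2+\left\lceil\frac{d-2}{p-1}\right\rceil .\]

\begin{theorem}\label{groups}
Let $d\geq3$ and let $p$ be a prime.
\begin{itemize}
\item[(a)] If $F_2^d$ has a proper PL action on an orientable, $\F$-acyclic PL $n$-manifold, then $n\geq n(d,p)$.
\item[(b)] Let $\Gamma$ have a finite $d$-dimensional classifying space, and suppose $H^i(\Gamma;\Z\Gamma)$ is zero for $i\ne d$ and free abelian for $i=d$. Then $\Gamma$ is the fundamental group of a compact smooth manifold with boundary, of dimension $n(d,p)$, whose universal cover is $\Zp$-acyclic.
\end{itemize}
\end{theorem}

Part (b) applies to $F_2^d$. So $n(d,p)$ is the exact answer for this group, and the best bound that holds for all of these duality groups. It equals $2d$ when $p=2$ and $d+3$ when $p\geq d-1$, so it interpolates between \cite{BKK} and \cite{Av}. It never drops to $d+2$, and this answers the compact case of Avramidi's question for $F_2^d$.

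\begin{corollary}\label{rational}
For $d\geq3$, the least dimension of a compact PL manifold with fundamental group $F_2^d$ and rationally acyclic universal cover is $d+3$.
\end{corollary}

Thus, in codimension two, inverting finitely many primes never removes the obstruction to thickening. Theorem \ref{groups}(a) and the corollary are proved in Section \ref{actions}, and Theorem \ref{groups}(b) in Section \ref{sharp}.

We do not prove the analogue of (b) for complexes.

\begin{question}
Is the bound in Theorem \ref{spheres} attained for all $e$ and $p$?
\end{question}

Nor do we decide whether the mod $p$ Singer conjecture holds in dimension $5$, a question discussed in \cite{AOS} and \cite{ANP}.

\subsection*{On Section \ref{moore}}
The obstruction comes from the homotopy type of the complement. The complement of $K$, together with the local complements near the simplices of $K$, is a diagram of spaces whose homology lies in a single degree. We show that this diagram cannot exist if the degree is too low. This is a form of Steenrod's problem on equivariant Moore spaces, whose relevance to manifold models was observed in \cite{Av}. Carlsson gave the first counterexample to Steenrod's problem (\cite{Ca}), and Smith showed that it is always solvable rationally (\cite{Sm}). Our argument combines truncated group rings of free groups, which play the role that Stallings' theorem plays in \cite{FKT} and \cite{ANP}, with the map $w\mapsto w^{\otimes p}$ that underlies Steenrod's reduced powers.

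\medskip
Until Section \ref{sharp}, homology, cohomology and tensor products are over $\F$.

\section{On diagrams of Moore spaces}\label{moore}

We first show the mechanism in a small example. We then state the obstruction, and prove it at the end of the section.

\subsection{There is no logarithm mod $p$}\label{log}
Let $\pi$ be a group, $I\subset\F[\pi]$ the augmentation ideal, and $W=H_1(\pi)$. Define linear maps on $\F[\pi]$ by
\[ \varepsilon(g)=[g]\in W,\qquad \delta(g)=[g]^{\otimes p}\in W^{\otimes p}. \]
The map $\delta$ vanishes on $I^{p+1}$. Indeed, $\delta((g_0-1)\cdots(g_p-1))$ is a $(p+1)$-fold finite difference of a polynomial of degree $p$.

Suppose $x,y,z\in\pi$ have pairwise independent classes with $[x]+[y]+[z]=0$. We would like to lift this relation to the group ring. That is, we want Laurent polynomials $\xi(x),\eta(y),\zeta(z)$ that $\varepsilon$ takes to $[x],[y],[z]$ and whose sum is zero. For $\pi=\Z^2$ and $xyz=1$, truncated logarithms do this modulo $I^p$. But it can never be done modulo $I^{p+1}$. If $\xi=\sum a_ix^i$, then by Fermat's little theorem
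\[\delta(\xi)=\Big(\sum a_ii^p\Big)[x]^{\otimes p}=\Big(\sum a_ii\Big)[x]^{\otimes p}=[x]^{\otimes p},\]
and $[x]^{\otimes p},[y]^{\otimes p},[z]^{\otimes p}$ are linearly independent.

Roughly speaking, an embedding in too small a dimension would produce such a logarithm.

\subsection{The obstruction}
Let $\mathcal C$ be a small category. For us it will be a finite poset or a group. A \emph{diagram} is a functor from $\mathcal C$ to spaces, and a \emph{module} is a functor from $\mathcal C$ to $\F$-vector spaces. Homology and tensor products are taken object by object.

To allow wild embeddings and noncompact quotients we use towers, that is, inverse sequences. A tower of modules is \emph{pro-zero} if each term receives the zero map from some later term. Towers that become isomorphic in the abelian category of pro-modules are \emph{pro-isomorphic}. The reader may wish to think of constant towers on a first reading.

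Let $V$ be a module and $m\geq1$. A \emph{Moore tower of type $(V,m)$} is a tower of diagrams $E_1\leftarrow E_2\leftarrow\cdots$ such that
\begin{itemize}
\item the tower $\widetilde H_s(E_r)$ is pro-isomorphic to $V$ for $s=m$ and is pro-zero for all other $s\geq-1$,
\item there is an $s_0$ such that $H_s(E_r)=0$ for all $r$ and all $s>s_0$.
\end{itemize}

\begin{proposition}\label{obstruction}
Let $V\neq0$ be a module of finite projective dimension. Suppose that
\begin{equation}\label{ext}
\Ext^i(V,V^{\otimes j})=0\quad\text{for }\ 2\leq j\leq p\ \text{ and }\ i\leq (p-1)(m-1)+2.
\end{equation}
Then there is no Moore tower of type $(V,m)$.
\end{proposition}

We may assume that all spaces in a Moore tower are path connected. They are nonempty by the case $s=-1$. By the case $s=0$, after passing to a subsequence each $E_{r+1}(c)$ maps into a single path component of $E_r(c)$. These components form a Moore tower of the same type.

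\subsection{Replacing spaces by graphs}\label{graphs}
Let $X_\bullet$ be the singular simplicial set of a path connected space $X$. Define an oriented graph $G_q$ with vertex set $X_0\sqcup X_q$ and edge set $X_{q+1}$. A simplex with vertices $v_{-1},v_0,\dots,v_q$ is an edge from its vertex $v_{-1}$ to its face $v_0\cdots v_q$. Each $G_q$ is connected. Letting the simplicial operators act on $v_0,\dots,v_q$ gives a simplicial graph $G_\bullet$ that is natural in $X$.

Put $W_q=H_1(G_q)$. There is an exact sequence of simplicial vector spaces
\[0\to W_\bullet\to\F[X_{\bullet+1}]\to\F[X_0]\oplus\F[X_\bullet]\to\F\to0 .\]
The first-vertex map from $X_{\bullet+1}$ to the constant simplicial set $X_0$ is a homotopy equivalence. Regarding $W_\bullet$ as a chain complex, we therefore get a natural isomorphism
\begin{equation}\label{shift}
H_s(W_\bullet)\cong\widetilde H_{s+1}(X).
\end{equation}

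\subsection{The group ring without a base point}\label{L}
Let $G$ be a connected oriented graph and $W=H_1(G)$. For a vertex $x$, let $I_x$ be the augmentation ideal of $\F[\pi_1(G,x)]$. Since this group is free, $I_x^j/I_x^{j+1}=W^{\otimes j}$. So $x\mapsto I_x/I_x^{p+1}$ is a local system $\mathcal I$ on $G$, filtered with constant quotients $W,W^{\otimes2},\dots,W^{\otimes p}$.

The last of these is a subsystem. Hence $H_1(G)\otimes W^{\otimes p}$ is a space of $1$-cycles in the cellular chain complex $C_*(G;\mathcal I)$. Let
\[L=C_*(G;\mathcal I)\,/\,\big(H_1(G)\otimes W^{\otimes p}\big).\]
This is a chain complex in degrees $0$ and $1$, natural in $G$.

Let $t$ be the cyclic permutation of the factors of $T=W^{\otimes p}$ and let $\nu=1+t+\dots+t^{p-1}$. Put $Z=\ker(1-t)$ and $Z'=\ker\nu$. Given a basis of $W$, the module $T$ over $\Z/p$ is the sum of a free module and the span of the $p$-th tensor powers of the basis vectors. It follows that $w\mapsto w^{\otimes p}$ induces natural linear isomorphisms of $W$ with $Z/\im\nu$ and with $Z'/\im(1-t)$. So we have natural exact sequences
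\begin{align}
0\to Z\to T\to\im(1-t)\to0,&\qquad 0\to\im(1-t)\to Z'\to W\to0,\label{seq1}\\
0\to Z'\to T\to\im\nu\to0,&\qquad 0\to\im\nu\to Z\xrightarrow{\ \varphi\ } W\to0,\label{seq2}
\end{align}
where $\varphi(w^{\otimes p})=w$.

The maps $\varepsilon$ and $\delta$ of Section \ref{log} are not affected by moving the base point along an edge. So they define natural chain maps, with targets in degree $0$,
\begin{equation}\label{factor}
\varepsilon\colon L\to W,\qquad\delta\colon L\to Z,\qquad\text{with}\quad\varepsilon=\varphi\circ\delta .
\end{equation}

\begin{lemma}\label{kernel}
The map $\varepsilon$ is onto. Its kernel has a natural finite filtration in which each quotient is acyclic or is $W^{\otimes j}$, placed in degree $0$ or $1$, with $2\leq j\leq p$.
\end{lemma}

\begin{proof}
Write $C=C_*(G)$, and let $\widetilde C$ be the kernel of the augmentation. Then $H_1(G)\subset\widetilde C\subset C$ has successive quotients $W$ in degree $1$, an acyclic complex, and $\F$ in degree $0$. The filtration of $\mathcal I$ gives a filtration of $\ker\varepsilon$ with quotients
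\[\widetilde C\otimes W,\qquad C\otimes W^{\otimes j}\quad(2\leq j<p),\qquad (C/H_1(G))\otimes W^{\otimes p}.\]
Refine it using the filtration of $C$.
\end{proof}

\subsection{Proof of Proposition \ref{obstruction}}
Suppose there is a Moore tower. Apply Section \ref{graphs} to each of its spaces, and Section \ref{L} to each of the resulting graphs. Taking total complexes turns $W,T,Z,Z'$ and $L$ into towers of chain complexes of modules, for which (\ref{seq1}), (\ref{seq2}) and (\ref{factor}) still hold. By (\ref{shift}) and the Eilenberg--Zilber and K\"unneth theorems, the homology of $W^{\otimes j}$ is pro-isomorphic to $V^{\otimes j}$ in degree $j(m-1)$ and is pro-zero in the other degrees.

Let $P$ be a projective resolution of $V$ of finite length, shifted to begin in degree $m-1$. For a tower $Y$ of chain complexes, let $h^i(Y)$ be the tower of vector spaces $H^i(\Hom(P,Y_r))$. Short exact sequences in $Y$ give long exact sequences in $h^*$. There is a spectral sequence with finitely many columns in which the terms contributing to $h^i(Y)$ are $\Ext^{i+b-m+1}(V,H_b(Y_r))$. So, up to pro-isomorphism,
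\begin{equation}\label{h}
h^i(W^{\otimes j})=\Ext^{\,i+(j-1)(m-1)}(V,V^{\otimes j}).
\end{equation}
In particular, $h^0(W)=\Hom(V,V)\neq0$ and $h^i(W)=0$ for $i<0$. By (\ref{ext}), we also have $h^i(W^{\otimes j})=0$ for $i\leq2$ and $2\leq j\leq p$.

\subsubsection*{A logarithm exists}
By Lemma \ref{kernel}, $h^1(\ker\varepsilon)$ is built from subquotients of $h^1(W^{\otimes j})$ and $h^2(W^{\otimes j})$ with $2\leq j\leq p$. So it vanishes, and $\varepsilon\colon h^0(L)\to h^0(W)$ is onto. By (\ref{factor}), this map factors through $h^0(Z)$. Hence $h^0(Z)\neq0$.

\subsubsection*{A logarithm does not exist}
Let $i\leq0$. Then $h^i(T)=0$ and $h^{i-2}(W)=0$, so (\ref{seq1}) gives
\[ h^i(Z)\twoheadleftarrow h^{i-1}(\im(1-t))\hookrightarrow h^{i-1}(Z').\]
In the same way, (\ref{seq2}) shows that $h^i(Z')$ is a subquotient of $h^{i-1}(Z)$. So $h^0(Z)$ is a subquotient of $h^{-2s}(Z)$ for every $s\geq0$.

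We claim that the homology of $Z$ vanishes above degree $ps_0$. This can be checked for one space of the tower at a time. There $W_\bullet$ has no homology above degree $s_0$. So it is simplicially homotopy equivalent to a simplicial vector space whose normalized chain complex vanishes above degree $s_0$. Functors applied degreewise preserve simplicial homotopies, so we may make this replacement. The normalized complex of $W_\bullet^{\otimes p}$ then vanishes above degree $ps_0$, and it contains that of $Z$. This proves the claim.

By the spectral sequence, $h^{-2s}(Z)=0$ for large $s$. Hence $h^0(Z)=0$, which is a contradiction.\qed

\section{Van Kampen--Flores complexes (and where they do not embed)}\label{embed}

Let $K$ be a van Kampen--Flores complex of dimension $e$ and put $d=e+1$. Let $\mathcal C$ be the poset of simplices of $K$, including $\emptyset$, with an arrow $\tau\to\sigma$ whenever $\sigma\subset\tau$. We will define a module $V$, check the hypothesis of Proposition \ref{obstruction}, and then get a Moore tower from an embedding.

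\subsection{Two combinatorial properties}
We use augmented cochain complexes and grade them by the number of vertices. So $\emptyset$ has degree $0$ and the top simplices of $K$ have degree $d$. For simplices $\rho\subset\sigma$ of $K$, let
\begin{itemize}
\item $C(\sigma,\rho)$ be spanned by the simplices $\tau$ with $\tau\cap\sigma=\rho$,
\item $J(\sigma)$ be spanned by the pairs of simplices $(\tau_1,\tau_2)$ with $\tau_1\cap\tau_2=\sigma$.
\end{itemize}
These are subquotients of the cochain complexes of $K$ and $K*K$.

\begin{lemma}\label{comb}
The cohomology of $C(\sigma,\rho)$ is concentrated in degree $d$, and that of $J(\sigma)$ is concentrated in degree $2d$.
\end{lemma}

\begin{proof}
Both statements pass to joins by the K\"unneth formula. So let $K$ consist of the subsets of size at most $d$ of a set of size $2d+1$.

Up to a shift by $|\rho|$, the complex $C(\sigma,\rho)$ belongs to the subsets of size at most $d-|\rho|$ of the complement of $\sigma$. That complement has more than $d$ elements. So this is a skeleton of a simplex, and the first statement follows.

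Let $B(a,b,N)$ be the complex of pairs of disjoint subsets of $\{1,\dots,N\}$ of sizes at most $a$ and $b$. Up to a shift by $2|\sigma|$, $J(\sigma)$ is the cochain complex of $B(a,a,N)$ with $a=d-|\sigma|$ and $N=2d+1-|\sigma|\geq 2a+1$. So it is enough to show that $B(a,b,N)$ has cohomology only in degree $a+b$ when $N\geq a+b+1$.

If $N=a+b+1$, the open cone on $B(a,b,N)$ is the set of vectors in $\mathbb R^N$ whose $(a+1)$-st largest coordinate is zero. This set projects homeomorphically to $\mathbb R^N/\mathbb R(1,\dots,1)$, so $B(a,b,N)$ is a sphere of dimension $a+b-1$. For larger $N$, sort the pairs by which of the two subsets, if any, contains $N$. This filters the cochain complex. One quotient is that of $B(a,b,N-1)$. The others are those of $B(a-1,b,N-1)$ and $B(a,b-1,N-1)$, shifted by one, and are absent when $a=0$ or $b=0$ respectively. Now use induction on $N$.
\end{proof}

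\subsection{The module of meridians}
Let
\[V(\sigma)=H^d(C(\sigma,\sigma)).\]
In the usual grading this is $H^e_c$ of the open star of $\sigma$, where the open star of $\emptyset$ is $K$. Extension by zero makes $V$ a module. It is nonzero on the top simplices.

\begin{lemma}\label{vanish}
The module $V$ has finite projective dimension, and $\Ext^i(V,V^{\otimes j})=0$ for all $j\geq2$ and $i<d$.
\end{lemma}

\begin{proof}
Let $P_\tau$ be the module with $P_\tau(\sigma)=\F$ for $\sigma\subset\tau$ and $P_\tau(\sigma)=0$ otherwise. Then $\Hom(P_\tau,U)=U(\tau)$, so $P_\tau$ is projective. The modules $C^a=\bigoplus_{|\tau|=a}P_\tau$ form a cochain complex whose value at $\sigma$ is $C(\sigma,\sigma)$. By Lemma \ref{comb},
\[0\to C^0\to\dots\to C^d\to V\to0\]
is a projective resolution. Hence $\Ext^i(V,U)$ is the homology in degree $d-i$ of the chain complex $\mathcal K_a(U)=\bigoplus_{|\tau|=a}U(\tau)$ with the simplicial boundary map.

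The tensor power $(C^*)^{\otimes j}$ is a resolution of $V^{\otimes j}$ that ends in degree $jd$. Its terms are sums of the modules
\[P_{\tau_1}\otimes\dots\otimes P_{\tau_j}=P_{\tau_1\cap\dots\cap\tau_j}.\]
Now $\mathcal K_*(P_\rho)$ is the augmented chain complex of the simplex $\rho$. It is acyclic unless $\rho=\emptyset$, in which case it is $\F$ in degree $0$. Comparing the two spectral sequences of the double complex $\mathcal K_*((C^*)^{\otimes j})$, we find
\[\Ext^i(V,V^{\otimes j})\cong H^{(j-1)d+i}(J_j),\]
where $J_j$ is the cochain complex spanned by the tuples $(\tau_1,\dots,\tau_j)$ with empty intersection.\footnote{This is the $j$-wise deleted join, familiar from Tverberg-type theorems.}

To such a tuple attach the chain $\sigma_2\supset\dots\supset\sigma_j=\emptyset$, where $\sigma_l=\tau_1\cap\dots\cap\tau_l$. The coboundary can only enlarge the $\sigma_l$. So $J_j$ is filtered by $\sum|\sigma_l|$, and the associated graded complex is the sum over all chains of
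\[J(\sigma_2)\otimes C(\sigma_2,\sigma_3)\otimes\dots\otimes C(\sigma_{j-1},\sigma_j).\]
By Lemma \ref{comb}, each summand has cohomology only in degree $jd$. Therefore so does $J_j$.
\end{proof}

\subsection{The complement is a Moore tower}
Let $S$ be an $\F$-homology $n$-sphere, let $A\subset S$ be compact, and let $f\colon A\to K$ be a continuous surjection with $\F$-acyclic point inverses.

\begin{lemma}\label{tower}
If $m=n-e-1\geq1$, then there is a Moore tower of type $(V,m)$.
\end{lemma}

\begin{proof}
For $\sigma\neq\emptyset$, let $\sigma^*$ be the dual cone of $\sigma$. This is the subcomplex of the barycentric subdivision of $K$ spanned by the barycenters of the simplices containing $\sigma$. Let $U_r(\sigma)$ be the open $1/r$-neighborhood of $f^{-1}(\sigma^*)$ in $S$, and let $U_r(\emptyset)=S$. Then
\[E_r(\sigma)=U_r(\sigma)-A\]
is a tower of diagrams with no homology above degree $n$. Since $S$ is an orientable $\F$-homology manifold, duality (see \cite{Br}) gives isomorphisms, natural in $r$ and $\sigma$,
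\begin{equation}\label{dual}
H_s(U_r(\sigma),E_r(\sigma))\cong \check H^{n-s}_c(U_r(\sigma)\cap A).
\end{equation}

To compute the right side, let $O_r(\sigma)\subset K$ consist of the points whose barycentric coordinates at the vertices of $\sigma^*$ add up to more than $1-1/r$. Put $O_r(\emptyset)=K$. Then $O_1(\sigma)$ is the open star of $\sigma$, and $K-O_r(\sigma)$ deformation retracts to $K-O_1(\sigma)$. By this and the Vietoris--Begle theorem,
\[\check H_c^*(f^{-1}O_r(\sigma))\cong H^*_c(O_r(\sigma))\cong H^*_c(O_1(\sigma)).\]
By compactness, the towers $U_r\cap A$ and $f^{-1}O_r$ are cofinal in each other. So, by Lemma \ref{comb}, the right side of (\ref{dual}) is pro-isomorphic to $V$ when $n-s=e$. Otherwise it is pro-zero, except for $H^0(K)$ at $\sigma=\emptyset$.

For $\sigma\neq\emptyset$, the compact set $f^{-1}(\sigma^*)$ is acyclic, again by Vietoris--Begle. It has a basis of compact polyhedral neighborhoods, so $\widetilde H_*(U_r(\sigma))$ is pro-zero. For $\sigma=\emptyset$ the only reduced homology of $U_r$ is $H_n(S)$, which maps isomorphically to the exceptional term $H^0(K)$. The lemma now follows from the exact sequence of the pair $(U_r,E_r)$.
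\end{proof}

\subsection*{Proof of Theorem \ref{spheres}}
Put $m=\lceil (e-1)/(p-1)\rceil\geq1$ and suppose that $n\leq e+1+m$. After suspending $S$, we may assume that equality holds. Since $(p-1)(m-1)<e-1$, we have
\[(p-1)(m-1)+2<d.\]
So (\ref{ext}) holds by Lemma \ref{vanish}. Then Lemma \ref{tower} contradicts Proposition \ref{obstruction}.\qed

\subsection*{Proof of Theorem \ref{four}}
If $k$ has characteristic $p$, then a $k$-homology sphere is an $\F$-homology sphere. If $k$ has characteristic $0$, the same is true for all but finitely many $p$, because there are only finitely many links. For $e=2$, Theorem \ref{spheres} gives $n\geq5$ for every $p$.\qed

\begin{remark}
In codimension two we have $m=1$, and (\ref{ext}) involves only $\Ext^0$, $\Ext^1$ and $\Ext^2$. This is why the size of $p$ is irrelevant there. It also shows where we use that $K$ has dimension at least $2$. For the graphs $K_5$ and $K_{3,3}$, which do embed in $\mathbb S^3$, Lemma \ref{vanish} stops just short of $\Ext^2$.
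\end{remark}

\section{Obstructions for products of free groups}\label{actions}

Now let $\mathcal C$ be the group $\Gamma=F_2^d$. The cohomology $H^*(\Gamma;\F\Gamma)$ is concentrated in degree $d$. We call this module $V$.

\begin{lemma}\label{free}
The module $V$ has finite projective dimension, and $\Ext^i_{\F\Gamma}(V,V^{\otimes j})=0$ for all $j\geq2$ and $i<d$.
\end{lemma}

\begin{proof}
The module $V$ is the external tensor product of $d$ copies of $V_1=H^1(F_2;\F F_2)$, and $V_1$ has a finite free resolution of length one. By the K\"unneth formula, it is enough to show that $\Hom_{F_2}(V_1,V_1^{\otimes j})=0$. By this resolution and Bieri--Eckmann duality (\cite{BE}),
\[\Hom_{F_2}(V_1,V_1^{\otimes j})\cong H_1(F_2;V_1^{\otimes j})\cong H^0(F_2;V_1^{\otimes (j-1)}).\]
The contractions of a nonzero invariant tensor span a nonzero, finite dimensional, invariant subspace of $V_1$. This subspace is a finite set. So it is enough to show that a finite index subgroup $H\leq F_2$ fixes no nonzero vector of $V_1$.

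Now $V_1$ is the space of locally constant functions $\partial F_2\to\F$ modulo the constants. Suppose $g\psi-\psi$ is constant for all $g\in H$. Evaluating at a fixed point of $g$ shows that $g\psi=\psi$. Since the orbits of $H$ in $\partial F_2$ are dense, $\psi$ is constant.
\end{proof}

\subsection*{Proof of Theorem \ref{groups}(a)}
Let $M$ be the manifold, put $m=\lceil(d-2)/(p-1)\rceil\geq1$, and suppose that $n\leq d+1+m$. Passing to the interior and multiplying by a Euclidean space, we may assume that $M$ has no boundary and $n=d+1+m$. Replacing the generators of $\Gamma$ by their squares, we may assume that $\Gamma$ preserves the orientation. The action is free since $\Gamma$ is torsion-free.

Exhaust $M/\Gamma$ by finite subcomplexes, let $Y_1\subset Y_2\subset\cdots$ be their preimages in $M$, and put $E_r=M-Y_r$. Since $M$ is acyclic, Poincar\'e duality gives isomorphisms of towers of modules
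\[\widetilde H_s(E_r)\cong H_c^{n-s-1}(Y_r).\]
The complex $C_*(M)$ is a free resolution of $\F$, so it is chain homotopy equivalent to a finite free resolution $P$. By finite generation, the equivalence $P\to C_*(M)$ lands in some $C_*(Y_r)$, and the chain homotopy on $C_*(M)$ carries each $C_*(Y_r)$ into a later one. Applying $\Hom_\Gamma(-,\F\Gamma)$ shows that the tower $H_c^*(Y_r)$ is pro-isomorphic to $H^*(\Gamma;\F\Gamma)$.

So $E_r$ is a Moore tower of type $(V,m)$. Since $(p-1)(m-1)+2<d$, this contradicts Lemma \ref{free} and Proposition \ref{obstruction}.\qed

\subsection*{Proof of Corollary \ref{rational}}
A manifold of dimension $d+3$ is given by \cite{Av}, or by Theorem \ref{groups}(b). Conversely, let $N$ be any manifold as in the statement, and map it to a finite classifying space. On universal covers, the algebraic mapping cone is a finite complex of finitely generated free $\Z\Gamma$-modules that is contractible over $\mathbb Q\Gamma$. A contraction involves only finitely many denominators. So $\widetilde N$ is $\F$-acyclic for some $p$, and $\dim N\geq n(d,p)\geq d+3$.\qed

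\begin{remark}
It is suggested in \cite{Av} that such manifolds may occur as fixed sets of homotopically trivial $\Z/p$-actions on aspherical manifolds with fundamental group $F_2^d$. For smooth actions and odd $p$, the fixed set must have dimension at least $n(d,p)$. Indeed, $F_2^d$ has trivial center, so the action lifts to the universal cover and commutes with $F_2^d$. The fixed set there is $\F$-acyclic by Smith theory, and it is orientable since $p$ is odd. So Theorem \ref{groups}(a) applies.
\end{remark}

\section{Manifolds that attain the bound}\label{sharp}

This section is devoted to Theorem \ref{groups}(b). For $p=2$ we may take an aspherical thickening of dimension $2d$ (\cite{St}), so let $p$ be odd. As in \cite{Av}, we build an equivariant Moore space, regard it as the boundary of a Poincar\'e pair, and do surgery. At a fixed prime we must also control the stable homotopy type of the Moore space. So we obtain it by desuspending the dualizing spectrum of \cite{Kl}.

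Let $B$ be a finite $d$-dimensional classifying space for $\Gamma$. Put $R=\Zp\Gamma$ and $D=H^d(\Gamma;R)$, which is a free $\Zp$-module. Put $n=n(d,p)$ and $m=n-d-1$. Then
\[m\geq2,\qquad n\geq6,\qquad d\leq(p-1)(m-1)+2 .\]
Let $X$ be a wedge of $p$-local $m$-spheres with $H_m(X;\Z)=D$. We write $SX$ for its unreduced suspension, based at a pole.

Let $P\subset\mathbb R^N$ be a regular neighborhood of $B$, with $N$ large. The $p$-localization of
\[\mathbf X=\Sigma^{n-N}\Sigma^\infty(\widetilde P/\partial\widetilde P)\]
is a spectrum with a $\Gamma$-action whose only homology is $D$, in degree $m+1$. Forgetting the action, it is $\Sigma^\infty SX$. So it is classified by a map $B\to B\Aut(\Sigma^\infty SX)$, where $\Aut$ denotes the monoid of self homotopy equivalences.

\begin{proposition}\label{lift}
This map lifts to $B\Aut(X)$.
\end{proposition}

We first deduce the theorem, and then prove the proposition.

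\subsection{From the lift to a manifold}
We use Wall's $\pi$--$\pi$ theorem (\cite{Wa}) in its version with local coefficients (\cite{An}, \cite{TW}).

\begin{theorem}[$\pi$--$\pi$ theorem]\label{pipi}
Let $(B,A)$ be a pair of finite connected complexes with $\pi_1A\cong\pi_1B=\Gamma$ via the inclusion. Let $g\colon(M,\partial M)\to(B,A)$ be a map from a compact, stably framed $n$-manifold, $n\geq6$, such that cap product with $g_*[M]$ gives Poincar\'e--Lefschetz duality for $(B,A)$ with coefficients in $R$. Then $g$ is framed bordant to a map that induces isomorphisms on fundamental groups and on homology with coefficients in $R$.
\end{theorem}

Proposition \ref{lift} gives a fibration $A\to B$ with fiber $X$, which we regard as a pair $(B,A)$ by means of the mapping cylinder. Its Thom isomorphism gives
\[H_{i+m+1}(B,A;U)\cong H_i(\Gamma;D\otimes U)\]
for every $R$-module $U$. In particular, $H_n(B,A;\Zp)\cong H_d(\Gamma;D)\cong\Zp$. Cap product with a generator is, up to a unit, the Bieri--Eckmann isomorphism $H^i(\Gamma;U)\to H_{d-i}(\Gamma;D\otimes U)$. Hence $C_*(B,A;R)$ is equivalent to the finite free complex $C^{n-*}(B;R)$, and $(B,A)$ satisfies Poincar\'e--Lefschetz duality over $R$.

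The suspension spectrum of $B/A$ is the homotopy orbit spectrum of $\mathbf X_{(p)}$, which is $\Sigma^{n-N}\Sigma^\infty(P/\partial P)_{(p)}$. The collapse map $\mathbb S^N\to P/\partial P$ therefore gives an element of $\pi_n^s(B,A)$ whose Hurewicz image is a generator. By the Pontryagin--Thom construction, this element is a map $(M,\partial M)\to(B,A)$ from a compact, stably framed manifold.

Next we make $A$ finite. Since $m\geq2$, we have $\pi_1A=\Gamma$. Attach finitely many cells to $\partial M$ so that its map to $A$ becomes an isomorphism on $\pi_0$ and $\pi_1$. The first nonzero relative homology module over $R$ is finitely generated. By the Hurewicz theorem it is the localization of the relative homotopy group, so finitely many more cells kill it. Continue in this way. In a high enough degree the module is stably free, and after wedging on some spheres we attach cells along a basis. This factors $\partial M\to A$ through a finite complex that has the same fundamental group and $R$-homology as $A$.

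Now Theorem \ref{pipi} produces a compact $n$-manifold with fundamental group $\Gamma$ and $\Zp$-acyclic universal cover. This proves Theorem \ref{groups}(b).

\subsection{The unstable homotopy of $X$}
Let $\Psi$ be the homotopy fiber of $X\to QX=\Omega^\infty\Sigma^\infty X$. It is $(2m-2)$-connected. We use the Goodwillie tower of the identity (\cite{Go}, \cite{Jo}). It is natural in $X$, converges for simply connected $X$, begins with $QX$, and has layers
\[D_j(X)=\Omega^\infty\big((\partial_j\wedge X^{\wedge j})_{h\Sigma_j}\big),\]
where $\partial_j$ is a finite wedge of spheres of dimension $1-j$. So $\Psi$ is built from the layers with $j\geq2$, and $D_j(X)$ is $j(m-1)$-connected.

Put $q=p(m-1)+1$. This is the first degree in which $D_p(X)$ can have homotopy. Let
\[\Pi=\im\big(\pi_qD_p(X)\to\pi_q\Psi\big).\]
The group $GL(D)$ of homotopy classes of self equivalences of $X$ acts on all these groups. Fix an integer $\lambda$ that is a primitive root mod $p$, and regard it as a scalar in $GL(D)$.

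\begin{lemma}\label{weights}
The action of $\lambda$ by conjugation, minus the identity, is invertible on $\Hom(D,\pi_s\Psi)$ for $s<q$ and on $\Hom(D,\pi_q\Psi/\Pi)$.
\end{lemma}

\begin{proof}
The targets have finite filtrations whose quotients are subquotients of $\pi_*D_j(X)$ with $2\leq j\leq p-1$. For such $j$ the order of $\Sigma_j$ is prime to $p$. So $\pi_*D_j(X)$ is a quotient of $\pi_*(\partial_j\wedge\mathbb S^{jm})\otimes D^{\otimes j}$, and $\lambda$ acts on it by $\lambda^j$. On the corresponding piece of $\Hom(D,-)$ it acts by $\lambda^{j-1}$, and $\lambda^{j-1}-1$ is a unit in $\Zp$.
\end{proof}

Let $\Phi_*$ and $\Phi$ be the homotopy fibers of the maps from $B\Aut_*(X)$ and $B\Aut(X)$ to $B\Aut(\Sigma^\infty SX)$, where $\Aut_*$ denotes the pointed equivalences. There is a fibration $X\to\Phi_*\to\Phi$. The loop space of $\Phi_*$ is the space of pointed lifts of $X\to QX$ to $X$, so
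\[\pi_i\Phi_*=\Hom(D,\pi_{m+i-1}\Psi).\]
In particular, $\Phi_*$ and $\Phi$ are simply connected. We get a $GL(D)$-equivariant map
\[\mathrm{ad}\colon\pi_iX\to\Hom(D,\pi_{m+i-1}\Psi)\]
whose image dies in $\pi_i\Phi$. Let $\Lambda\subset\pi_{q-m+1}X$ be the span of the iterated Whitehead products of $p-1$ elements of $\pi_mX=D$.

\begin{lemma}\label{inner}
The elements $\mathrm{ad}(w)(x)$, for $w\in\Lambda$ and $x\in D$, span $\Pi$.
\end{lemma}

\begin{proof}
We first check naturality. For a pointed map $g\colon Y\to X$ between wedges of local $m$-spheres, consider
\[\Map_*(Y,X)\to\Map(Y,X)\to\Map(\Sigma^\infty SY,\Sigma^\infty SX).\]
The homotopy fiber of the first map over $g$ is $\Omega X$, and it maps to the homotopy fiber of the composite. This gives a homomorphism
\[\pi_iX\to\Hom(H_m(Y;\Z),\pi_{m+i-1}\Psi)\]
that is natural in $g$ and is $\mathrm{ad}$ when $g$ is the identity. Taking $Y$ to be one sphere shows that $\mathrm{ad}(w)(x)$ is natural for all pointed maps of such wedges. Its image in $\pi_*X$ is the boundary of $w$ in the evaluation fibration of $\Map(\mathbb S^m,X)$ at $x$. By G. W. Whitehead's theorem (\cite{Wh}), this is $\pm[w,x]$.

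Now let $X_0$ be a wedge of $p$ local $m$-spheres $x_1,\dots,x_p$. Call an element of a homotopy group of $X_0$, $\Psi(X_0)$ or $D_j(X_0)$ \emph{multilinear} if it dies when any one sphere is collapsed. Taking multilinear parts is exact, since they are cut out by commuting idempotents. The layers $D_j(X_0)$ with $j<p$ have no multilinear part. So the maps
\[\pi_qD_p(X_0)\to\pi_q\Psi(X_0)\to\pi_qX_0\]
are isomorphisms on multilinear parts.

By Hilton's theorem (\cite{Hi}) and the Jacobi identity, the multilinear part of $\pi_qX_0$ is spanned by the classes $[w,x_p]$, where $w$ is an iterated Whitehead product of $x_1,\dots,x_{p-1}$ in some order. The elements $\mathrm{ad}(w)(x_p)$ are multilinear and lift these classes up to sign. So they span the multilinear part of $\pi_q\Psi(X_0)$.

Finally, $\pi_qD_p(X)$ is a quotient of $\pi_{1-p}(\partial_p)\otimes D^{\otimes p}$. So it is spanned by the images of multilinear elements under maps $X_0\to X$. The lemma follows by naturality.
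\end{proof}

\subsection{Proof of Proposition \ref{lift}}
Extend the given map over $B\times\mathbb S^1$ by smashing $\mathbf X$ with the $p$-local sphere spectrum on which the generator of $\Z=\pi_1\mathbb S^1$ acts with degree $\lambda$. We first try to lift this extension to $B\Aut_*(X)$. The obstructions lie in
\[H^{i+1}\big(\Gamma\times\Z;\Hom(D,\pi_{m+i-1}\Psi)\big).\]
By Lemma \ref{weights}, these groups vanish when $m+i-1<q$, that is, when $i+1<(p-1)(m-1)+2$. If $d<(p-1)(m-1)+2$, we get a lift over the $d$-skeleton, which contains $B$, and we are done.

So let $d=(p-1)(m-1)+2$. We have a lift over the $(d-1)$-skeleton. By the last part of Lemma \ref{weights}, the next obstruction comes from cohomology with coefficients in $\Hom(D,\Pi)$. After restricting to $B$, it is the image of a class
\[o\in H^d(\Gamma;\Hom(D,\Pi)).\]
We will show that $o$ dies once we forget the base point.

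For an $R$-module $U$, the resolution $C^*(B;R)$ of $D$ gives natural isomorphisms
\[D\otimes_\Gamma\Hom(D,U)\cong H^d(\Gamma;\Hom(D,U))\cong\Ext^d_R(D,U)\cong H_0(\Gamma;U).\]
Evaluation is also a natural map $D\otimes_\Gamma\Hom(D,U)\to H_0(\Gamma;U)$, and it is onto since $D$ is free over $\Zp$. A natural endomorphism of the functor $H_0(\Gamma;-)$ is multiplication by an element of $\Zp$. So evaluation is an isomorphism. Under it, the map
\[\mathrm{ad}_*\colon H^d(\Gamma;\Lambda)=D\otimes_\Gamma\Lambda\longrightarrow H^d(\Gamma;\Hom(D,\Pi))\cong H_0(\Gamma;\Pi)\]
takes $x\otimes w$ to the class of $\mathrm{ad}(w)(x)$. By Lemma \ref{inner}, it is onto.

Hence $o$ comes from $H^d(\Gamma;\pi_{d-1}X)$, and so it vanishes in $H^d(\Gamma;\pi_{d-1}\Phi)$. This is the last obstruction to lifting the map on $B$ to $B\Aut(X)$.\qed

\end{document}
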